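\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\demo}{{\it Proof. }}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\title{\Large On the profinite genus of subgroups\\ of virtually free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated subgroup of a finitely generated virtually free group $G$ is determined by its images in finite quotients up to finitely many $\Aut(G)$-orbits. For a free group we show that the finite quotients determine the minimal size of the Stallings graph in the orbit, and that for a generic subgroup they determine the orbit itself. The proofs use an analogue of the Ribes--Zalesskii theorem for modules.
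\end{abstract}

\section{Introduction}

O.~Bogopolski and F.~Grunewald~\cite{BG} proved that finite quotients distinguish the conjugacy classes of finitely generated subgroups in free groups and in certain virtually free groups. S.~Chagas and P.~Zalesskii~\cite{CZ} extended this to all finitely generated virtually free groups. We study the problem which arises when inner automorphisms are replaced by arbitrary ones: to what extent do finite quotients determine the position of a subgroup in the group?

By a {\it pair} $(G,H)$ we mean a finitely generated virtually free group $G$ with a finitely generated subgroup $H$. We write $\wh G$ for the profinite completion of $G$ and $\ov H$ for the closure of $H$ in $\wh G$.

\begin{defn}{\rm Two pairs $(G,H)$ and $(G',H')$ are {\it profinitely equivalent} if some isomorphism $\wh G\to\wh{G'}$ takes $\ov H$ onto $\ov{H'}$. The {\it genus} of $(G,H)$ is the set of isomorphism classes of pairs which are profinitely equivalent to it.}
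\end{defn}

By the usual compactness argument, two pairs are profinitely equivalent if and only if they have the same finite quotients $(G/N,\,HN/N)$ up to isomorphism.

The genus can be arbitrarily large, even in a fixed free group $F$ of rank $n\geqslant 2$. Indeed, M.~Dunwoody~\cite{DuT} found finite groups $Q$ for which the normal subgroups $H$ with $F/H\cong Q$ form arbitrarily many $\Aut(F)$-orbits, and all these pairs $(F,H)$ are profinitely equivalent by Gasch\"utz's lemma. So the general statement to look for is a finiteness theorem, like those of F.~Grunewald, P.~Pickel and D.~Segal~\cite{GPS} for polycyclic groups and of Y.~Liu~\cite{Liu} for hyperbolic 3-manifolds. The case $H=1$ was studied by F.~Grunewald and P.~Zalesskii~\cite{GZ}.

\medskip

{\bf Earlier results.} For elements of a free group the problem is known as the word measure conjecture (see~\cite{HMP,Xu}). Finite quotients have been shown to detect

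\begin{enumerate}
\item[--] free factors of free groups (D.~Puder and O.~Parzanchevski~\cite{PP}) and of virtually free groups (A.~Garrido and A.~Jaikin-Zapirain~\cite{GJ});\vspace*{-2mm}
\item[--] powers of primitive words and of the commutator $[x,y]$ (L.~Hanany, C.~Meiri and D.~Puder~\cite{HMP});\vspace*{-2mm}
\item[--] surface words (H.~Wilton~\cite{W}) and partial surface words (D.~Ascari and J.~Fruchter; see the account in~\cite{Xu});\vspace*{-2mm}
\item[--] automorphic orbits of elements in closed orientable surface groups (X.~Xu~\cite{Xu}).
\end{enumerate}

S.~Singh~\cite{Si} considered the finer relation of measure equivalence of subgroups of a free group. He treated subgroups containing the commutator subgroup and free products of known examples. Our main theorem puts no condition on the subgroup.

\begin{thm}\label{main} The genus of every pair $(G,H)$ is finite.
\end{thm}

In particular, outside finitely many $\Aut(G)$-orbits, every finitely generated subgroup of $G$ is non-automorphic to $H$ already in a finite characteristic quotient of $G$.

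For free groups we prove more. Let $F$ be free with basis $a_1,\dots,a_n$, where $n\geqslant 2$. Let $\Gamma(H)$ be the core, without base point, of the Stallings graph of $H$. The {\it complexity} $c(F,H)$ is the least number of edges of $\Gamma(\theta(H))$ for $\theta\in\Aut(F)$. It is computed by the algorithm of Whitehead and Gersten~\cite{Ge}. For $H=\langle h\rangle$ it is the length of a shortest automorphic image of $h$.

\begin{thm}\label{compl} Profinitely equivalent pairs $(F,H)$ and $(F,H')$ have the same complexity.
\end{thm}

For distinct letters $y,z\in\{a_1^{\pm1},\dots,a_n^{\pm1}\}$, count the vertices of valency 2 in $\Gamma(H)$ whose outgoing edges are labeled by $y$ and $z$. Let $t$ be the least of these numbers. We call $H$ {\it balanced} if each $a_i$ labels fewer than $(4n-4)t$ edges of $\Gamma(H)$. A subgroup generated by a fixed number of random reduced words of length $\ell$ is balanced with probability tending to 1 as $\ell\to\infty$ (see Section~\ref{sgen}).

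\begin{thm}\label{gen} If $H$ is balanced, then the genus of $(F,H)$ has one element. Moreover, every isomorphism $\wh{F'}\to\wh F$ realizing a profinite equivalence of a pair $(F',H')$ with $(F,H)$ takes $F'$ onto a conjugate of $F$.
\end{thm}

We do not compute the genus in general. We conjecture that it has one element if $F$ is free and $H$ is closed under taking roots.

All three theorems are deduced from the following analogue of the theorem of L.~Ribes and P.~Zalesskii~\cite{RZ} on products of subgroups. Throughout, $k$ is the field with two elements. A $G$-set $X$ is {\it of finite type} if it has finitely many orbits and all stabilizers $G_x$ are finitely generated. The profinite topology on a module is defined by its submodules of finite index.

\begin{thm}\label{lin} Let $F$ be a finitely generated free group, $D$ a finitely presented $kF$-module, and $X$ an $F$-set of finite type. For $x\in X$ let $B_x$ be a finitely generated $kF_x$-submodule of $D$, such that $gB_x=B_{gx}$ for all $g\in F$. Then for each $w\geqslant 0$ the set
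$$\bigcup_{S\subseteq X,\ |S|\leqslant w}\ \ \sum_{x\in S}B_x$$
is closed in the profinite topology of $D$.
\end{thm}

{\bf Methods.} We cut the space of ends of $G$ into two clopen parts and count the cosets of $H$ whose limit sets are split. For cyclic subgroups, such cuts were studied by C.~Cashen and N.~Macura~\cite{CM}. A cut defines a cohomology class in every finite covering, and Theorem~\ref{lin} allows us to recognize in $\wh G$ the classes of cuts which split few cosets. From such cuts we build a tree on which $H$ has a small quotient graph. This step adapts a theorem of W.~Dicks and M.~Dunwoody \cite[Theorem II.2.20]{DD} and uses the counting of crossings due to M.~Dunwoody and B.~Kr\"on (see~\cite{Kr}). Modules over free group algebras were applied to the detection of free factors in~\cite{GJ}. The proof of Theorem~\ref{lin} combines profinite trees, as in~\cite{RZ}, with a theorem of B.~Herwig and D.~Lascar~\cite{HL}. Theorem~\ref{gen} is a profinite counterpart of the generic Whitehead minimality established in~\cite{KSS,BNW}.

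In Section~2 we define the width of a pair and show that bounding it leaves finitely many pairs. Section~3 contains auxiliary statements. We prove Theorem~\ref{lin} in Section~4 and the other three theorems in Section~5.

\section{Pairs of bounded width}

\subsection{Notations}

In this section $G$ is a finitely generated virtually free group which is not virtually cyclic, and $X$ is a $G$-set of finite type. For a pair $(G,H)$ we take $X=G/H$. Fix a locally finite tree $T_0$ on which $G$ acts minimally and cocompactly with finite stabilizers. Its space of ends $\partial G$ is a Cantor set. An element $g$ of infinite order has an attracting point $g^+$ and a repelling point $g^-$, and the pairs $(g^+,g^-)$ are dense in $\partial G\times\partial G$.

Let $\mathcal B$ be the Boolean ring of clopen subsets of $\partial G$. We identify subsets with their characteristic functions and let $M$ be the $kG$-module $\mathcal B/\{\emptyset,\partial G\}$. A {\it cut} is an element of $\mathcal B$ other than $\emptyset$ and $\partial G$. Each edge of $T_0$ defines two complementary {\it edge cuts}. The {\it corners} of cuts $A,B$ are the four sets $A\cap B$, $A\cap B^c$, $A^c\cap B$, $A^c\cap B^c$. The first and the last are called {\it opposite}, and so are the other two. The cuts {\it cross} if all corners are nonempty, and are {\it nested} otherwise.

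A {\it hull} of a cut $A$ is a minimal finite subtree $K\subset T_0$ such that $A$ is constant on the ends of each component of $T_0\setminus K$. By minimality, the cut of every edge of $K$ crosses $A$. Cuts with disjoint hulls are nested. Hence, if a family $\mathcal F$ consists of finitely many $G$-orbits of cuts, the number $\nu_{\mathcal F}(A)$ of its members crossing $A$ is finite. Let $\nu_0(A)$ be the number of edges of $T_0$ whose cuts cross $A$. It bounds the size of a hull, so the cuts with a given value of $\nu_0$ form finitely many orbits.

Let $\Lambda_x\subseteq\partial G$ be the limit set of $G_x$. We say that $A$ {\it splits} $x\in X$ if $A$ is not constant on $\Lambda_x$. In this case the minimal subtree of $G_x$ meets a hull of $A$. A given vertex lies in this subtree for only finitely many $x$. So the number $\|A\|$ of elements split by $A$ is finite; we call it the {\it weight} of $A$.

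\begin{defn}{\rm Let $M_w\subseteq M$ be the span of the cuts of weight at most $w$. The {\it width} of $(G,X)$ is the least $w$ with $M_w=M$.}
\end{defn}

The width exists, since the edge cuts span $M$. It does not change if we keep $X$ and replace $G$ by a subgroup of finite index.

\subsection{Nested families of cuts}

\begin{lem}\label{sub} Let $C_1,C_2$ be opposite corners of crossing cuts $A,B$. If $f$ is the weight or one of the functions $\nu_{\mathcal F}$, $\nu_0$, then
$$f(C_1)+f(C_2)\leqslant f(A)+f(B).$$
A cut which is nested with $A$ and $B$ is nested with every corner.
\end{lem}

\demo If a corner splits $x$, then $A$ or $B$ splits $x$. If both $C_1$ and $C_2$ split $x$, then both $A$ and $B$ do. This settles the case of the weight. Similarly, a cut crossing $C_1$ and $C_2$ crosses $A$ and $B$, so it remains to prove the last statement. Let $E$ be nested with $A$ and $B$. After passing to complements, $E\subseteq A$, and either $E\subseteq B$ or $E^c\subseteq B$. The second case gives $A^c\cap B^c=\emptyset$, which is excluded. In the first case $E$ lies in a corner. $\Box$

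\begin{prop}\label{tree} Let $F$ be a free subgroup of rank $n$ and finite index in $G$. There is a $G$-tree $T$ whose oriented edges form a $G$-invariant family of cuts, with the following properties.

{\rm (1)} The edges of weight at most $w$ span $M_w$ for every $w$, and no edge has weight greater than the width.

{\rm (2)} $F$ acts freely on $T$, and $F\backslash T$ has at most $3n-3$ edges.

{\rm (3)} An edge lies on the axis of an element $g$ of infinite order if and only if it separates $g^+$ from $g^-$.
\end{prop}

\demo {\it Step 1.} Let $\mathcal E$ be a family of pairwise nested cuts which is closed under complements and consists of finitely many $G$-orbits. For $A\subset B$ in $\mathcal E$, only finitely many $C\in\mathcal E$ satisfy $A\subset C\subset B$. Indeed, let $K$ be a finite subtree containing hulls of $A$ and $B$. If a hull of $C$ misses $K$, then $C$ or $C^c$ lies in the set of ends of one component of $T_0\setminus K$, which forces $C=A$ or $C=B$. By \cite[Theorem 2.1]{DuA}, such a family is the set of oriented edges of a $G$-tree $T$, where $A\supseteq B$ if and only if some reduced path begins with $A$ and ends with $B$.

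An edge $A$ is on the axis of $g$ exactly when $g^jA\subsetneq A$ for some $j\ne 0$. By the north--south dynamics of $g$ this means that $A$ separates $g^+$ from $g^-$. So (3) holds. The same dynamics shows that no nontrivial element of $F$ fixes or inverts an edge. Every edge lies on an axis, so $T$ has no vertex of valency 1. If $A\supsetneq B$ are consecutive edges, an element with $g^+\in A\setminus B$ and $g^-\in A^c$ has an axis containing $A$ but not $B$. So $T$ has no vertex of valency 2. Thus $F\backslash T$ is a graph of groups for $F$ with trivial edge groups, in which the vertices with trivial group have valency at least 3. Such a graph has at most $3n-3$ edges.

\medskip

{\it Step 2.} We construct $\mathcal E$ by adding one orbit, with the complements, at a time. Let $R$ be the span of $\partial G$ and the cuts chosen so far. It is a subring of $\mathcal B$, since $\mathcal E$ is nested. Each new cut will have the least weight among the cuts outside $R$. Consequently, for each $E\in\mathcal E$:
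$$\text{\it $E$ is not a sum of cuts of smaller weight.}\eqno{(*)}$$

Suppose that $R\ne\mathcal B$. Let $\mathcal C$ be the family of cuts outside $R$ for which the triple $(\|A\|,\nu_{\mathcal E}(A),\nu_0(A))$ is lexicographically least. It consists of finitely many orbits. Choose $A\in\mathcal C$ with the least $\nu_{\mathcal C}(A)$.

Suppose that $A$ crosses $E\in\mathcal E$. By $(*)$, each of $E$ and $E^c$ contains a corner of weight at least $\|E\|$. By Lemma~\ref{sub}, the corners opposite to these have weight at most $\|A\|$. One of them lies in $E$ and the other in $E^c$. Since $E\in R$ and $A\notin R$, they cannot both lie in $R$. Each of them crosses fewer members of $\mathcal E$ than $A$, by the last statement of Lemma~\ref{sub}. This contradicts the choice of $A$.

Suppose that $A$ crosses $B=gA$. None of $A,A^c,B,B^c$ lies in $R$, so some two opposite corners lie outside $R$. Apply Lemma~\ref{sub} to the four functions $\|\cdot\|,\nu_{\mathcal E},\nu_0,\nu_{\mathcal C}$. They take the same values on $A$ and $B$. The inequality for $\nu_{\mathcal C}$ is strict, since $A\in\mathcal C$ crosses $B$ and no corner. Hence one of the two corners has a lexicographically smaller quadruple than $A$, a contradiction.

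So we may add the orbit of $A$. By the bound in Step~1, the process stops, with $R=\mathcal B$. The choice of weights gives (1). For $1\ne g\in F$, some cut separates $g^+$ from $g^-$, and hence so does some member of $\mathcal E$. Therefore $F$ acts freely. $\Box$

\begin{prop}\label{fin} Given $n\geqslant2$, $m$ and $w$, there are only finitely many isomorphism classes of pairs $(G,H)$ of width at most $w$ in which $G$ has a normal free subgroup $F$ of rank $n$ and index $m$.
\end{prop}

\demo Take $T$ from Proposition~\ref{tree}. The group $G$ is the group of all pairs $(q,\varphi)$, where $q\in G/F$ and $\varphi$ is a lift to $T$ of the action of $q$ on $F\backslash T$. So there are finitely many possibilities for $G$ with its action on $T$. Fix one of them.

The finite subgroups of $G$ form finitely many conjugacy classes. If $H$ is infinite, let $T_H$ be its minimal subtree, which is a union of axes. If an edge $A$ lies in $gT_H$, then $A$ splits $gH$ by (3). Hence $T_H$ has at most $l=(3n-3)w$ orbits of edges under $H$. It follows that $H$ is generated by elements which move a given vertex $v\in T_H$ by at most $2l+1$. After a conjugation, $v$ lies in a fixed finite set. This leaves finitely many possibilities for $H$. $\Box$

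\subsection{A formula for the complexity}\label{stau}

Let $G=F$ be free of rank $n\geqslant 2$ and let $T_0$ be its Cayley tree. Then $M$ is the first cohomology of $T_0$ with finite supports and coefficients in $k$. A cochain represents a cut if its sum along each line is 1 exactly when the cut separates the ends of the line. Thus $M$ is generated by the cuts $A_i$ of the edges from $1$ to $a_i$, subject to the single relation
$$\sum_{i=1}^n(1+a_i^{-1})A_i=0.\eqno{(1)}$$

For a subgroup $N$ of finite index write $H^1(N)=\operatorname{Hom}(N,k)$. Summation of cochains over the fibers of $T_0\to N\backslash T_0$ defines a map
$$\tau_N:M\to H^1(N).$$
It identifies $H^1(N)$ with the module of $N$-coinvariants of $M$. For $N'\leqslant N$, the map $\tau_N$ is $\tau_{N'}$ followed by the transfer. Explicitly, for $1\neq g\in N$,
$$\tau_N(A)(g)=\#\{u\in N/\langle g\rangle:\ A\text{ separates }ug^+\text{ from }ug^-\}\bmod 2.\eqno{(2)}$$

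\begin{lem}\label{form} Let $X=F/H$. Then
$$c(F,H)=\sum_{w\geqslant0}\bigl(n-\dim\tau_F(M_w)\bigr).$$
Moreover, $F$ has a basis in which no edge cut has weight greater than the width.
\end{lem}

\demo For any basis, $\|A_i\|$ is the number of edges of $\Gamma(H)$ labeled by $a_i$. The classes $\tau_F(A_i)$ are independent, so at least $n-\dim\tau_F(M_w)$ of the $A_i$ have weight greater than $w$. Summing over $w$ gives the inequality $\geqslant$.

Now take $T$ from Proposition~\ref{tree}. By its property (3) and formula (2), $\tau_F$ takes an edge of $T$ to the class dual to its image in $F\backslash T$. Choose edges $E_1,\dots,E_n$ whose classes form a basis of $H^1(F)$, such that those of weight at most $w$ span $\tau_F(M_w)$ for every $w$. The other edges of $F\backslash T$ form a maximal subtree. Collapsing it, we obtain a rose, and so a basis of $F$. The core graph of $H$ has at most $\|E_i\|$ edges over the $i$-th petal. This gives the inequality $\leqslant$ and the last statement. $\Box$

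\section{Auxiliary statements}

Let $F$ be a finitely generated free group. By M.~Hall's theorem, every finitely generated subgroup $H$ is closed in the profinite topology of $F$, and $\ov H=\wh H$. So an $F$-set $X=\bigsqcup F/H_i$ of finite type embeds in its completion $\wh X=\bigsqcup\wh F/\ov{H_i}$.

A {\it coset system} is a finite system of equations $t_iy=t_jy'$ and $t_iy=y'$ in unknowns $t_1,t_2,\dots$, where $y,y'$ lie in $F$-sets of finite type. It makes sense to solve it in $F$ or in $\wh F$.

\begin{thm}\label{HL} {\rm \cite[Theorem 3.3]{HL}.} A coset system which has a solution in $\wh F$ has a solution in $F$.
\end{thm}

Adding equations in finite $F$-sets, we see that every solution in $\wh F$ is a limit of solutions in $F$.

Let $F$ act freely and cocompactly on a tree $T$, and let $\wh T$ be the inverse limit of the quotients of $T$ by the normal subgroups of finite index. The group $\wh F$ acts freely on $\wh T$. Vertices and edges are called {\it cells}. A closed subgraph of $\wh T$ is {\it connected} if its image in each of these finite graphs is connected. A finite union of closed connected subgraphs is a disjoint union of finitely many such subgraphs, its {\it components}.

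A {\it measure} with values in a profinite $k$-space is a finitely additive function on clopen sets. For a measure $z$ on the edges, $\partial z$ is the sum of its images under the two endpoint maps. We recall the acyclicity of $\wh T$.

\begin{lem}\label{acy} The map $\partial$ is injective. If $K\subseteq\wh T$ is a closed connected subgraph, then every measure of total mass $0$ on the vertices of $K$ is the boundary of a measure on the edges of $K$ with values in the same space.
\end{lem}

\demo It suffices to consider values in $k$. If $N$ has finite index in $F$ and $N^2$ is generated by the squares of its elements, then every cycle in $N^2\backslash T$ maps to $0$ in $N\backslash T$. This gives injectivity. The second statement holds for finite connected graphs and follows by compactness. $\Box$

\section{A separability theorem for modules}

\subsection{Trees of spaces}

\begin{defn}{\rm A {\it tree of spaces} consists of a finitely generated free group $F$ acting freely and cocompactly on a tree $T$, a $kF$-module $D$, and a finite subspace $E_c\subseteq D$ for each cell $c$. We require that $gE_c=E_{gc}$, that $E_e\subseteq E_v$ whenever $v$ is an endpoint of $e$, and that the sequence
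$$\bigoplus_eE_e\overset{\partial}{\longrightarrow}\bigoplus_vE_v\overset{\sigma}{\longrightarrow}D\longrightarrow0\eqno{(3)}$$
is exact. Here $\partial$ places a vector at both endpoints of its edge, and $\sigma$ is the sum.}
\end{defn}

We need five elementary facts.

\medskip

(a) {\it Every finitely presented module $D$ has such a structure over the Cayley tree, with $E_1$ containing any given finite set.} Enlarge the set to a finite generating set. Choose a ball in $F$ containing all group elements which occur in a finite set of defining relations. Let $E_1$ be spanned by the translates of the generators by this ball. Put $E_g=gE_1$, and let each edge space be the intersection of its two vertex spaces. The defining relations hold in the cokernel of $\partial$, so (3) is exact.

\medskip

(b) {\it A subtree $Y$ on which a subgroup acts cocompactly carries a tree of spaces with module $D(Y)=\sum_{v\in Y}E_v$.} Indeed, if $\partial z$ is supported on a subtree, then so is $z$: otherwise consider the edge of its support which is farthest from the subtree.

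\medskip

(c) {\it If a submodule $B$ is spanned by the spaces $B\cap E_v$, then $D/B$ with the images of the $E_c$ is a tree of spaces.} This follows at once from (3).

\medskip

(d) {\it The $F$-set $O=\bigcup_vE_v\subseteq D$ is of finite type.} By (3) and the argument in (b), the cells $c$ with $p\in E_c$ form a subtree for each $p\in O$. The stabilizer of $p$ acts cocompactly on it, since the pairs $(c,b)$ with $b\in E_c$ form finitely many orbits.

\medskip

(e) {\it There is a homomorphism from $D$ to a finite $kF$-module $W$ which is injective on every $E_v$.} Take a finite space $W$ of large dimension and lift a maximal subtree of $F\backslash T$ to $T^*\subseteq T$. Choose successively embeddings $j_v:E_v\to W$, $v\in T^*$, which agree on the edge spaces. Each element $a$ of the corresponding basis of $F$ comes with an edge $e$ from $v$ to $av'$, where $v,v'\in T^*$. Let $a$ act on $W$ by any automorphism taking $j_{v'}(a^{-1}b)$ to $j_v(b)$ for all $b\in E_e$. By (3) the $j_v$ extend to the required homomorphism.

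\medskip

Facts (a) and (e) give the known residual finiteness of finitely presented modules (cf.~\cite{GJ}), that is, Theorem~\ref{lin} for $w=0$.

Let $\wh D$ be the profinite completion of the module $D$. For $g\in\wh F$ and $c\in T$ put $E_{gc}=gE_c\subseteq\wh D$. The sequence (3) remains exact after completion. The elements of the first two completed terms are called {\it 1-chains} and {\it 0-chains}. Over an orbit $\wh Fc$, a chain is an $E_c$-valued measure on $\wh F$. A chain {\it on} a closed set $K$ is a chain supported in $K$. By compactness, a chain on $K_1\cup K_2$ is a sum of chains on $K_1$ and on $K_2$.

A chain $u$ also defines a $\wh D$-valued measure: $u(U)$ is the sum in $\wh D$ of the part of $u$ over the clopen set $U$. This is compatible with $\partial$, and by (e) the measure has the same support as $u$. So Lemma~\ref{acy} gives:
$$\begin{array}{c}\text{\it if $u$ is a 0-chain on a closed connected subgraph $K$ and $\sigma(u)=0$,}\\
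\text{\it then $u=\partial z$ for a 1-chain $z$ on $K$.}\end{array}\eqno{(4)}$$

For a closed subgraph $K$, let $\wh D(K)$ consist of the elements $\sigma(u)$, where $u$ is a 0-chain on $K$. Let $D_f(K)$ consist of those for which $u$ can be taken with finite support. For $p\in\wh D$, let $\wh T_p$ be the closed subgraph formed by the cells $c$ with $p\in E_c$.

\subsection{Relations in the completed module}

\begin{lem}\label{near} Let $z$ be a 1-chain, $P\subseteq\wh D$ a finite subspace, and $N$ an open normal subgroup of $\wh F$. There is an open normal subgroup $N'\leqslant N$ of $\wh F$ such that every $N'$-orbit $U$ of edges with $z(U)=p\in P$ lies in $N\wh T_p$.
\end{lem}

\demo For $p\in P$, the union of the $E_e$ over the edges $e\notin N\wh T_p$ is compact and does not contain $p$. Choose a finite quotient module of $\wh D$ in which each $p$ remains outside the corresponding union, and let $N'$ act trivially on it. In this quotient the image of $z(U)$ lies in the image of $E_e$ for every $e\in U$. $\Box$

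\begin{lem}\label{disj} Let $K_1,\dots,K_r$ be pairwise disjoint closed connected subgraphs. If $d_j\in\wh D(K_j)$ and $\sum d_j=0$, then $d_j\in D_f(K_j)$ for all $j$.
\end{lem}

\demo Write $d_j=\sigma(u_j)$ with $u_j$ on $K_j$, and $\sum u_j=\partial z$. Let $P$ be the span of the $d_j$, and let $\delta_j$ be the measure of mass $d_j$ concentrated at a vertex of $K_j$. By Lemma~\ref{acy}, $u_j+\delta_j$ is the boundary of a measure on $K_j$, the sum $\sum\delta_j$ is the boundary of a $P$-valued measure, and $z$ is the sum of these measures. Hence $z$ takes values in $P$ on clopen sets disjoint from $\bigcup K_j$.

Choose an open normal subgroup $N$ so that the set $V$ of vertices of $NK_1$ misses $K_2,\dots,K_r$ and misses every $\wh T_p$, $p\in P$, which is disjoint from $K_1$. Then $d_1=\partial z(V)$ is the value of $z$ on the set of edges having exactly one endpoint in $V$. This set misses $\bigcup K_j$. Divide it into $N'$-orbits $U$ as in Lemma~\ref{near}. For $p=z(U)$, the graph $\wh T_p$ meets $V$ and therefore meets $K_1$. So $p\in D_f(K_1)$. Summing over $U$ gives $d_1\in D_f(K_1)$. $\Box$

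\begin{lem}\label{inj} The natural map $\wh O\to\wh D$ is injective.
\end{lem}

\demo Let $p\in E_v$ and $p'\in E_{v'}$, where $v,v'\in T$, and suppose that $p=gp'\ne0$ in $\wh D$ with $g\in\wh F$. Let $N$ be any open normal subgroup acting trivially on the module $W$ from (e). It suffices to find $f\in F\cap Ng$ with $p=fp'$.

The 0-chain with the vector $p$ at $v$ and at $gv'$ is a boundary $\partial z$. By Lemma~\ref{acy}, $z$ takes values in $P=\{0,p\}$. Take $N'$ from Lemma~\ref{near}. In the finite graph $N'\backslash\wh T$, the edges on which $z$ equals $p$ contain a path from the image of $v$ to the image of $gv'$. Lift it to a path in $T$ starting at $v$. The lift ends at $fv'$ for some $f\in F\cap Ng$.

Each edge $e$ of the lift lies in $N\wh T_p$. So $E_e$ contains a vector with the same image in $W$ as $p$. Since the vertex spaces embed in $W$, it follows by induction along the path that $p$ lies in the spaces of all its cells. Finally, $p$ and $fp'$ lie in $E_{fv'}$ and have the same image in $W$, so they are equal. $\Box$

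\begin{lem}\label{cert} Let $b_1,\dots,b_r\in O$ and $g_1,\dots,g_r\in\wh F$, and suppose that $\sum g_jb_j=0$. There is a coset system, whose unknowns include $t_1,\dots,t_r$, such that

{\rm (1)} it has a solution in $\wh F$ with $t_j=g_j$;

{\rm (2)} each of its solutions in $F$ satisfies $\sum t_jb_j=0$.

\noindent All its equations have the form $ty=t'y'$.
\end{lem}

\demo Let $b_j\in E_{v_j}$. The 0-chain with the vectors $g_jb_j$ at the vertices $g_jv_j$ is a boundary $\partial z$, and $z$ takes values in the span $P$ of the $g_jb_j$. By compactness there is an open normal subgroup $N$ with the following property: whenever some of the graphs $N\wh T_p$, $p\in P$, have a common vertex, the corresponding graphs $\wh T_p$ have one too. Take $N'$ from Lemma~\ref{near}.

For a vertex $y$ of $N'\backslash\wh T$, form the list $L_y$ of the values of $z$ on the edges at $y$, with loops counted twice, and of the vectors $g_jb_j$ with $g_jv_j\in y$. The sum of this list is $0$, and $y\subseteq N\wh T_p$ for each $p\in L_y$. So the whole list lies in one vertex space. Hence there is $h_y\in\wh F$ with $h_y^{-1}p\in O$ for all $p\in L_y$.

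Introduce an unknown $t_y$ for each $y$. For an edge with endpoints $y,y'$ and value $p$, and for each $j$ with $g_jv_j\in y$, impose respectively
$$t_y(h_y^{-1}p)=t_{y'}(h_{y'}^{-1}p),\qquad t_jb_j=t_y(h_y^{-1}g_jb_j).$$
These are equations in the $F$-set $O$. By Lemma~\ref{inj}, $t_y=h_y$, $t_j=g_j$ is a solution. For a solution in $F$, add up the identities $t_y\sum_{p\in L_y}h_y^{-1}p=0$. The terms coming from edges cancel in pairs, and $\sum t_jb_j=0$ remains. $\Box$

\subsection{Proof of Theorem~\ref{lin}}

Let $d\in D$ lie in the closure of the given set. Use (a) with $E_1$ containing $d$ and generators of the modules $B_x$, where $x$ runs over representatives of the orbits of $X$. For each representative choose a subtree $Y_x$ which contains the vertex $1$ and on which $F_x$ acts cocompactly. Put $Y_{gx}=gY_x$ for $g\in F$, and $\wh Y_{gx}=g\ov{Y_x}$ for $g\in\wh F$. Each cell of $T$ lies in $Y_x$ for only finitely many $x$.

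\medskip

{\bf Cliques.} A finite nonempty set $C\subseteq\wh X$ is a {\it clique} if $\wh Y_C=\bigcap_{x\in C}\wh Y_x$ is nonempty. Suppose that $gc\in\wh Y_C$, where $g\in\wh F$ and $c\in T$. Since $\wh F$ acts freely, it follows that $g^{-1}C\subseteq X$ and that $c\in Y_x$ for all $x\in g^{-1}C$. So every clique is a translate of a clique in $X$.

Now let $C\subseteq X$. Then the above element $g$ solves the coset system $t(g^{-1}x)=x$, $x\in C$, and is a limit of its solutions in $F$. Therefore $\wh Y_C$ is the closure of the tree $Y_C=\bigcap_{x\in C}Y_x$; in particular it is connected. The group $F_C=\bigcap_{x\in C}F_x$ acts cocompactly on $Y_C$, since the tuples $(c,x_1,\dots,x_{|C|})$ with $c\in\bigcap Y_{x_i}$ form finitely many $F$-orbits. By Hall's theorem, $\wh Y_C$ is the completion of $Y_C$ with respect to $F_C$. Put
$$B_{C,v}=E_v\cap\sum_{x\in C}B_x\quad(v\in Y_C),\qquad B_C=\sum_{v\in Y_C}B_{C,v}.$$
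By (b) and (c), the $kF_C$-module $D_C=D(Y_C)/B_C$ is a tree of spaces over $Y_C$. A chain $u$ on $\wh Y_C$ has a {\it reduction} $\ov u$, which is a chain for $D_C$. Every chain for $D_C$ lifts to a chain with the same support.

A {\it $C$-chain} is a 0-chain on $\wh Y_C$ with zero reduction. Over an orbit $\ov{F_C}v$, it is a measure with values in $B_{C,v}$. An element of $\wh D$ is {\it $C$-finite} if it equals $\sigma(u)$ for a finitely supported 0-chain $u$ on $\wh Y_C$ with $\sigma(\ov u)=0$ in $\wh{D_C}$. We extend these two notions to all cliques by translation. If $C\subseteq C'$, then a $C$-chain supported in $\wh Y_{C'}$ is a $C'$-chain.

The space $B_x$ is spanned by the $B_{\{x\},v}$. By compactness there is therefore a set $S\subseteq\wh X$ with $|S|\leqslant w$ such that
$$d=\sum_{x\in S}\sigma(u_x),\qquad u_x\text{ is an }\{x\}\text{-chain}.\eqno{(5)}$$

\begin{lem}\label{elim} We have $d=\sum_Cs_C$, where $C$ runs over the cliques contained in $S$ and $s_C$ is $C$-finite.
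\end{lem}

\demo List these cliques as $C_1,C_2,\dots$ in order of non-decreasing size. We show by induction on $r$ that
$$d=\sum_{i<r}s_{C_i}+\sum_{i\geqslant r}\sigma(u_i),$$
where $s_{C_i}$ is $C_i$-finite and $u_i$ is a $C_i$-chain. For $r=1$ this is (5). For the inductive step put $C=C_r$, $Y=\wh Y_C$ and $p=\sigma(u_r)$. The formula shows that $p\in\wh D(K)$, where $K$ is the union of the $\wh Y_{C_i}$, $i>r$, and finitely many vertices. After a translation we may assume that $C\subseteq X$.

\medskip

{\it Step 1. We show that $p\in\wh D(Y\cap K)+D_f(Y)$.} Let $K_0$ be the component of $Y\cup K$ containing $Y$. Write $p$ as the sum of an element $p_0\in\wh D(K\cap K_0)$ and of elements coming from the other components. Since $p\in\wh D(Y)$, Lemma~\ref{disj} gives $p+p_0\in D_f(K_0)$. Hence $p+s\in\wh D(K\cap K_0)$ for some $s\in D_f(Y)$.

So $p+s=\sigma(u)=\sigma(u')$ with $u$ on $Y$ and $u'$ on $K\cap K_0$. By (4), $u+u'=\partial z+\partial z'$ with $z$ on $Y$ and $z'$ on $K\cap K_0$. The chain $u+\partial z=u'+\partial z'$ is supported in $Y\cap K$, and its sum is $p+s$.

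\medskip

{\it Step 2.} Thus $p\in\wh D(K')$, where $K'\subseteq Y$ is the union of finitely many vertices and of the nonempty graphs $\wh Y_{C\cup C_i}$, $i>r$. These cliques $C\cup C_i$ are strictly larger than $C$, so they come later in the list. Write $p=\sum\sigma(u_j')$, where the $u_j'$ are chains on the components $K_j'$ of $K'$.

By (4), $u_r+\sum u_j'$ is the boundary of a chain on $Y$. Since $\ov{u_r}=0$, we get $\sum\sigma(\ov{u_j'})=0$ in $\wh{D_C}$. Apply Lemma~\ref{disj} and (4) to the tree of spaces $D_C$, and lift the resulting chains. We obtain finitely supported 0-chains $f_j$ and 1-chains $z_j$ on $K_j'$ such that $u_j'+f_j+\partial z_j$ has zero reduction. Therefore
$$p=\sigma\Bigl(\sum f_j\Bigr)+\sigma(\beta),\qquad \sigma\Bigl(\sum\ov{f_j}\Bigr)=0,$$
where $\beta$ is a $C$-chain on $K'$. Decompose $\beta$ into a finitely supported $C$-chain $\beta_0$ and $C$-chains on the graphs $\wh Y_{C\cup C_i}$. The latter are $(C\cup C_i)$-chains, and we add them to the later terms. What remains is $s_C=\sigma(\beta_0+\sum f_j)$, which is $C$-finite. $\Box$

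\medskip

{\bf The coset system.} For each clique $C\subseteq S$ choose $g_C\in\wh F$ with $C^0=g_C^{-1}C\subseteq X$. We have
$$s_C=g_C\sum_lh_{C,l}\,b_{C,l},$$
where $h_{C,l}\in\ov{F_{C^0}}$, each $b_{C,l}$ lies in a vertex space of $Y_{C^0}$, and $\sum_lh_{C,l}\ov{b_{C,l}}=0$ in $\wh{D_{C^0}}$. We write three groups of equations.

1) Lemma~\ref{cert} for the last relation gives a coset system over $F_{C^0}$, with unknowns $t_{C,l}$ and some others. Regard its equations as equations in the induced $F$-set. Add an unknown $t_C$, and the equation $tF_{C^0}=t_CF_{C^0}$ for each of the old unknowns $t$. The new system has a solution with $t_C=g_C$ and $t_{C,l}=g_Ch_{C,l}$. For a solution in $F$, the elements $t_C^{-1}t$ solve the old system, whence
$$\sum_lt_{C,l}\,b_{C,l}\in t_CB_{C^0}\subseteq\sum_{y\in C^0}B_{t_Cy}.$$

2) Write each $x\in S$ as $g_xx^0$ with $g_x\in\wh F$ and $x^0\in X$. Add unknowns $t_x$ and the equations $t_C(g_C^{-1}x)=t_xx^0$ for all $x\in C$. They hold for $t_x=g_x$.

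3) Apply Lemma~\ref{cert} to the relation $1\cdot d+\sum_{C,l}(g_Ch_{C,l})b_{C,l}=0$ in $\wh D$. Use the same unknowns $t_{C,l}$, and add the equation saying that the unknown at $d$ equals $1$.

The whole system has a solution in $\wh F$. By Theorem~\ref{HL} it has one in $F$. For this solution
$$d=\sum_{C,l}t_{C,l}\,b_{C,l}\in\sum_{x\in S}B_{t_xx^0}.$$
Since $|S|\leqslant w$, Theorem~\ref{lin} is proved. $\Box$

\section{The genus of a pair}

\subsection{The width is a profinite invariant}

Let $F$ be free of rank $n\geqslant2$ and let $X$ be an $F$-set of finite type. By Section~\ref{stau}, $\wh M$ is the inverse limit of the spaces $H^1(N)$ under transfer, where $N$ runs over the normal subgroups of finite index. Write its elements as $\mu=(\mu_N)$. The {\it support} of $\mu_N$ is the set of orbits $Nx\subseteq X$ such that $\mu_N$ is nonzero on $N\cap F_x$. Put
$$\Sigma_w=\{\mu\in\wh M:\ \text{the support of each $\mu_N$ has at most $w$ elements}\}.$$
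We may use here the open subgroups of $\wh F$, their continuous homomorphisms to $k$, and their orbits and stabilizers in $\wh X$. So the $\wh F$-module $\wh M$ and its closed subsets $\Sigma_w$ depend only on the action of $\wh F$ on $\wh X$.

\begin{prop}\label{key} The set $\Sigma_w$ is the closure in $\wh M$ of the set consisting of $0$ and the cuts of weight at most $w$.
\end{prop}

\demo If $\tau_N(A)$ is nonzero on $N\cap F_x$, then by formula (2) the cut $A$ splits some element of $Nx$. So the cuts of weight at most $w$ lie in $\Sigma_w$.

Conversely, let $\mu\in\Sigma_w$ and fix a normal subgroup $N_0$ of finite index. We must find $m\in M$ which splits at most $w$ elements and satisfies $\tau_{N_0}(m)=\mu_{N_0}$. Let $L_x$ be the space of locally constant functions $\Lambda_x\to k$ modulo constants. It is zero if $F_x=1$. Otherwise it is the first cohomology with finite supports of the minimal subtree of $F_x$. Put $L=\bigoplus_xL_x$ and let $\rho:M\to L$ be the restriction map. Both $M$ and $L$ are finitely presented over $kN_0$, and hence so is
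$$D=\bigl(L\oplus H^1(N_0)\bigr)\big/\{(\rho(m),\tau_{N_0}(m)):m\in M\}.$$
Let $B_x$ be the image of $L_x$ in $D$, and let $d$ be the image of $\mu_{N_0}$.

Let $N\leqslant N_0$ be normal of finite index in $F$. The $N$-coinvariants of $L$ form the space $\bigoplus_{Nx}H^1(N\cap F_x)$. On coinvariants $\rho$ induces the restriction of homomorphisms, as one sees by summing cochains over $N$-orbits. Choose $m'\in M$ with $\tau_N(m')=\mu_N$. Then $\tau_{N_0}(m')=\mu_{N_0}$, so $d$ is the image of $\rho(m')$. Since $\mu\in\Sigma_w$, the image of $d$ in the $N$-coinvariants of $D$ lies in the sum of the images of at most $w$ of the $B_x$.

Every finite quotient module of $D$ factors through such coinvariants. By Theorem~\ref{lin} for the group $N_0$, we have $d\in\sum_{x\in S}B_x$ for some $S\subseteq X$ with $|S|\leqslant w$. By the definition of $D$, there is $m\in M$ with $\rho(m)\in\bigoplus_{x\in S}L_x$ and $\tau_{N_0}(m)=\mu_{N_0}$. $\Box$

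\begin{prop}\label{inv} The width of $(F,X)$ and the dimensions of the spaces $\tau_F(M_w)$ depend only on the action of $\wh F$ on $\wh X$.
\end{prop}

\demo By Proposition~\ref{key}, the closure of $M_w$ in $\wh M$ is the closed span of $\Sigma_w$. Its image in $H^1(F)$ is $\tau_F(M_w)$. By Proposition~\ref{tree}, $M_w$ is finitely generated. So $M/M_w$ is finitely presented and hence residually finite. Thus $M_w=M$ if and only if the closed span of $\Sigma_w$ is $\wh M$. $\Box$

\subsection{Proofs of Theorems~\ref{main} and~\ref{compl}}

Theorem~\ref{compl} follows from Lemma~\ref{form} and Proposition~\ref{inv}.

To prove Theorem~\ref{main}, fix a normal free subgroup $F$ of $G$, of rank $n$ and finite index $m$. Let $(G',H')$ be profinitely equivalent to $(G,H)$, and let $F'\leqslant G'$ be the normal subgroup of index $m$ corresponding to $F$. Since $\wh{F'}\cong\wh F$ is torsion-free, the virtually free group $F'$ is free, and its rank is $n$.

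Let $n\geqslant2$. The equivalence identifies the action of $\wh F$ on $\wh G/\ov H$ with the action of $\wh{F'}$ on $\wh{G'}/\ov{H'}$. By Proposition~\ref{inv}, the two pairs have the same width. By Proposition~\ref{fin}, there are finitely many possibilities for $(G',H')$.

Let $n\leqslant1$. Then there are finitely many possibilities for $G'$. Either $H'$ is finite, or it has the same finite index as $H$. In both cases it lies in one of finitely many conjugacy classes. $\Box$

\subsection{Proof of Theorem~\ref{gen}}\label{sgen}

We first justify the remark on random subgroups. Take $r$ independent random reduced words of length $\ell$. With probability tending to 1, folding affects only $o(\ell)$ edges, each $a_i$ labels $(1+o(1))r\ell/n$ edges, and each of the $n(2n-1)$ pairs of letters occurs at $(1+o(1))r\ell/(n(2n-1))$ vertices. Since $4n-4>2n-1$, the subgroup is balanced.

Now let $H$ be balanced, and let $w<(4n-4)t$ be the largest weight of the edge cuts $A_1,\dots,A_n$.

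\begin{lem}\label{edge} Every cut of weight at most $w$ is an edge cut.
\end{lem}

\demo Let $T_x$ be the minimal subtree of $F_x$ in the Cayley tree. For each vertex $v$, the cosets $x$ with $v\in T_x$ correspond bijectively to the vertices of $\Gamma(H)$, with the same outgoing labels. So for any two directions at $v$, at least $t$ of the trees $T_x$ leave $v$ in exactly these directions.

Let $A$ be a cut which is not an edge cut, and let $K$ be its hull. If $K$ is a vertex, then $A$ takes each of its two values on at least two directions. Hence at least $2(2n-2)$ pairs of directions have different values, and $\|A\|\geqslant(4n-4)t$.

Otherwise $K$ has two leaves. At a leaf $v$, the cut $A$ takes both values on the $2n-1$ directions leaving $K$. Hence it splits at least $(2n-2)t$ cosets $x$ with $T_x\cap K=\{v\}$. Again $\|A\|\geqslant(4n-4)t$. $\Box$

\medskip

Let $(F',H')$ be profinitely equivalent to $(F,H)$. Identify $\wh{F'}$ with $\wh F$ by the given isomorphism. As above, $F'$ is free of rank $n$. By Proposition~\ref{inv} and Lemma~\ref{form}, it has a basis $a_1',\dots,a_n'$ whose edge cuts $A_i'$ have weight at most $w$. By Proposition~\ref{key} and Lemma~\ref{edge}, each $A_i'$ is an $\wh F$-translate of some $A_j$ in $\wh M$. The images of the $A_i'$ in $H^1(F)$ are independent. So, after renumbering, $A_i'=g_iA_i$ with $g_i\in\wh F$.

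Relation (1) for $F'$ reads $\sum(g_i+a_i'^{-1}g_i)A_i=0$. Since (1) for $F$ is a defining relation of $\wh M$, there is a $k$-valued measure $\lambda$ on $\wh F$ with
$$\lambda\,(1+a_i^{-1})=g_i+a_i'^{-1}g_i,\qquad i=1,\dots,n.\eqno{(6)}$$
Let $Z_i$ be the closure of $\langle a_i\rangle$. The left side vanishes on every clopen union $U$ of cosets $gZ_i$. Hence both points on the right lie in $g_iZ_i$. If $U$ misses this coset, the restriction of $\lambda$ to $U$ is invariant under $Z_i\cong\wh{\mathbb Z}$. Such a measure is zero, since every clopen set is a union of smaller ones which an open subgroup of $Z_i$ permutes in orbits of even size.

Thus $\lambda$ is supported in $g_1Z_1\cap g_2Z_2$. Since $Z_1\cap Z_2=1$ and $\lambda\ne0$, the measure $\lambda$ is a single element $g\in\wh F$. Now (6) gives $a_i'=ga_i^{\pm1}g^{-1}$, and so $F'=gFg^{-1}$.

The subgroups $g^{-1}H'g$ and $H$ of $F$ have conjugate closures in $\wh F$. Free groups are subgroup conjugacy separable~\cite{BG}, so these subgroups are conjugate in $F$. Hence $(F',H')\cong(F,H)$. $\Box$

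\end{document}
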